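# Cyclic homology, local factors at the finite places and Tamagawa measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal X$ be a regular scheme, or more generally a local complete intersection, which is proper and flat over $\mathbb Z$. At every prime $p$, whatever the reduction, we compute the determinant of syntomic cohomology against the lattice furnished by cyclic homology. It is the local factor of $\zeta(\mathcal X,s)$ at $p$ multiplied by a value of a Gamma factor. This gives an adelic volume formula, and proves the formula conjectured by Flach and Morin for their correction factor, defined by means of syntomic cohomology.

## 1. Introduction

Connes and Consani showed in [CC] that Serre's archimedean local factors of a smooth projective variety over a number field are regularized determinants of an operator $\Theta$. This operator is obtained from the $\lambda$-operations on cyclic homology. They proposed to extend their formula to all places, and suggested that cyclic homology should supply the lattice needed in the theory of Tamagawa numbers of Bloch and Kato [BK].

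Flach and Morin [FM1] used this lattice to formulate a conjecture on the values $\zeta^*(\mathcal X,n)$ for a regular proper scheme $\mathcal X$ over $\mathbb Z$. To match the conjecture of Bloch and Kato they had to insert a factor $C(\mathcal X,n)$, defined prime by prime by $p$-adic Hodge theory. They conjectured (cf. [FM2], equation (1), and [Mo], §1.2) that its inverse is

$$
\Gamma(\mathcal X,n):=\prod_{0\le i<n}\Gamma(n-i)^{\chi_i},\qquad 
\chi_i:=\sum_j(-1)^{i+j}\dim H^j(\mathcal X_{\mathbb Q},\textstyle\bigwedge^iL).
\tag{1}
$$

Here $L$ is the cotangent complex, so that $\bigwedge^iL=\Omega^i$ on a smooth generic fibre. The case $n=1$ is due to Flach and Siebel [FS]. The case of a smooth projective scheme over a ring of integers is due to Flach, Krause and Morin [FKM].

This article treats arbitrary reduction. Let $X$ be a proper, flat local complete intersection (lci) over $\mathbb Z_p$. Denote its special fibre by $Y$, and define $\Gamma(X,n)$ by (1). The lattice of cyclic homology in weight $n-1$ is the truncated derived de Rham complex

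$$D(X):=R\Gamma(X,\mathrm{dR}/F^n).$$

The syntomic cohomology $R\Gamma_{\rm syn}(X,\mathbb Z_p(n))$ is the corresponding graded piece of topological cyclic homology [BMS]. It is the fibre of a difference $\iota-\varphi_n$, where $\varphi_n$ is a divided Frobenius. Replacing this difference by $\iota-t\varphi_n$ gives a complex $S_t(X)$ over the ring $\mathcal R=\mathbb Z_p\langle t\rangle$, the $p$-adic completion of $\mathbb Z[t]$. In §4 we construct an exponential map from $D(X)\otimes\mathcal R[1/p]$ to $S_t(X)[1][1/p]$.

**Theorem 1.1.** *Let $X$ be proper, flat and lci over $\mathbb Z_p$, and let $n\ge1$. The complex $S_t(X)$ is perfect over $\mathcal R$, and the exponential is an isomorphism over the fraction field of $\mathcal R$. Under this isomorphism*

$$
{\det}_{\mathcal R}\big(S_t(X)[1]\big)=\Gamma(X,n)\,Z(Y,p^{-n}t)\cdot{\det}_{\mathcal R}\big(D(X)\otimes\mathcal R\big),
\tag{2}
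$$

*where $Z(Y,T)$ is the zeta function of $Y$ over $\mathbb F_p$.*

Now let $\mathcal X$ be proper, flat and lci over $\mathbb Z$, and let $n>\dim\mathcal X$. Setting $t=1$, the exponential transports the measure defined by $D(\mathcal X)$ to syntomic cohomology. Let $\mu_p(\mathcal X,n)$ be the resulting volume of the cohomology of $\mathcal X_{\mathbb Z_p}$ with coefficients $\hat{\mathbb Z}(n)$ (cf. §6).

**Theorem 1.2.** *For every prime $p$ one has $\mu_p(\mathcal X,n)=|\Gamma(\mathcal X,n)|_p\,\zeta(\mathcal X_{\mathbb F_p},n)^{-1}$. If $\mathcal X_{\mathbb Q}$ is smooth, with Euler characteristic $e$, then*

$$
\prod_p\mu_p(\mathcal X,n)=\frac{1}{\Gamma(\mathcal X,n)\,\zeta(\mathcal X,n)}
=\frac{(2\pi)^{-e/2}}{\zeta(\mathcal X,n)}\cdot
\frac{\det_\infty(n-\Theta)|_{HC_{\rm even}(\mathcal X_{\mathbb C})}}{\det_\infty(n-\Theta)|_{HC_{\rm odd}(\mathcal X_{\mathbb C})}} .
\tag{3}
$$

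The third result is Theorem 7.1. It gives $C(\mathcal X,n)=\Gamma(\mathcal X,n)^{-1}$ for all $n\ge1$, including those where a local factor has a zero or a pole.

We add some comments on the scope of these statements.

1) There is no condition on $p$, on ramification, or on the singularities of $Y$, which may be non-reduced. Every regular proper flat scheme over $\mathbb Z$ is covered at all primes.

2) For $n\ge\dim Y$ all zeros and poles of $Z(Y,p^{-n}t)$ lie in the closed unit disc. Formula (2) then determines the whole local factor.

3) Formula (3) shows that the regularized determinant of $\Theta$ also occurs at the finite places, as a product of $p$-adic volumes.

4) Throughout, $\mathbb Z_p(n)$ means syntomic cohomology. In [FM1] it is defined by Bloch's cycle complex, and the exponential triangle is a hypothesis. The two definitions are expected to agree on regular schemes, and we do not prove this. Nor do we prove the special value conjecture itself, or the global Lefschetz formula envisaged in [CC].

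At $t=1$ our exponential is given by the Beilinson fibre sequence of Antieau, Mathew, Morrow and Nikolaus [AMMN]. An integral refinement of that sequence, built by a limit process in filtered prismatic cohomology, is the main tool of [FKM], the work closest to ours. We proceed differently. We show that the fibre sequence exists over the whole closed disc $|t|\le1$. An invertible function on this disc has constant absolute value, so the volume can be computed at $t=0$, where Frobenius has disappeared. The value at $t=0$ is the one found by Morin [Mo].

Removing Frobenius from an Euler characteristic is an idea that goes back to Milne [Mi], and to Angeltveit [An] in $K$-theory. The estimate of §4 is of the kind used by Colmez and Nizioł [CN].

Section 2 describes the lattice and fixes our conventions on determinants. Section 3 constructs $S_t$ and proves that it is perfect. Section 4 constructs the exponential, and Section 5 treats the special fibre. Theorems 1.1 and 1.2 are proved in Section 6, and the correction factor is computed in Section 7. The Appendix compares rigid and crystalline cohomology.

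## 2. The lattice of cyclic homology

In this section we relate $D(\mathcal X)$ and $\Gamma(\mathcal X,n)$ to the $\lambda$-operations, and we explain how volumes are computed.

### 2.1. The $\lambda$-decomposition

Let $\mathcal X$ be proper, flat and lci over $\mathbb Z$ or $\mathbb Z_p$. The derived exterior powers $\bigwedge^iL$ are perfect complexes on $\mathcal X$. The complex $\mathrm{dR}/F^n$ has a finite filtration with graded pieces $\bigwedge^iL[-i]$, $0\le i<n$. Hence $D(\mathcal X)$ is perfect over the base.

Suppose that the base is $\mathbb Z$ and that $\mathcal X_{\mathbb Q}$ is smooth. By [We], the summand of weight $j$ in cyclic homology is

$$HC_N^{(j)}(\mathcal X_{\mathbb C})=H^{2j-N}(\mathcal X_{\mathbb C},\Omega^{\le j}).$$

Thus $D(\mathcal X)$ is an integral structure on the part of weight $n-1$. The operator $\Theta$ of [CC] acts on $HC_N^{(j)}$ by $j-N$. In (3) all degrees $N\in\mathbb Z$ are included.

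**Lemma 2.1.** *For $n>\dim\mathcal X_{\mathbb Q}$, the quotient of regularized determinants in (3) equals $(2\pi)^{e/2}\,\Gamma(\mathcal X,n)^{-1}$.*

*Proof.* The Hodge spectral sequence degenerates. So $H^q(\Omega^i)$ occurs once in each weight $j=i+k$ with $k\ge0$, in a degree $N\equiv i+q \pmod 2$. On this copy $\Theta$ acts by $q-k$. The regularized product of the numbers $n-q+k$, $k\ge0$, is $\sqrt{2\pi}/\Gamma(n-q)$. By Hodge symmetry it occurs with exponent $\chi_q$, and $\sum_q\chi_q=e$. $\square$

### 2.2. Determinants and volumes

The ring $\mathcal R$ is regular and factorial. Its primes of height one are generated by $p$ and by the monic irreducible polynomials of $\mathbb Z_p[t]$. In particular

$$\mathcal R[1/p]^\times=p^{\mathbb Z}\cdot\mathcal R^\times. \tag{4}$$

Let $K$ be a perfect complex with torsion cohomology over $\mathcal R$ or $\mathbb Z_p$. Let $\operatorname{ch}(K)$ be the element, defined up to a unit, whose order at each prime $\mathfrak q$ of height one is $\sum_i(-1)^i\operatorname{length}H^i(K)_{\mathfrak q}$. The determinant of $K$ is the fractional ideal generated by $\operatorname{ch}(K)^{-1}$.

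Determinants commute with base change. Hence, if the specialization $K_a$ at $t=a\in\mathbb Z_p$ has finite cohomology, then $\operatorname{ch}(K_a)$ is the value of $\operatorname{ch}(K)$ at $a$.

Let $K$ and $K'$ be perfect over $\mathbb Z_p$, with a given isomorphism $K[1/p]\cong K'[1/p]$. If $\det K=f\cdot\det K'$, the *volume* of $K$ relative to $K'$ is $|f|_p$. It is the alternating product of the Haar measures of the groups $H^i(K)$, normalized so that the same product for $K'$ equals $1$.

## 3. Syntomic cohomology with a parameter

We first list the facts on prismatic cohomology that we use. We then define $S_t$ by an explicit Čech complex. From now on $p$ and $n\ge1$ are fixed, and rings and complexes are $p$-completed.

### 3.1. The Nygaard and Hodge filtrations

For a ring $R$, let $P^0(R)=\Delta_R\{n\}$ be its absolute prismatic cohomology with the $n$-th Breuil–Kisin twist. Let $P^m(R)$ be the $m$-th step of the Nygaard filtration. One has a canonical map and a divided Frobenius

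$$\iota,\ \varphi_n:P^n(R)\to P^0(R),$$

and $\mathbb Z_p(n)(R)$ is the fibre of $\iota-\varphi_n$. One also has a filtered comparison map $\gamma:P^\bullet(R)\to F^\bullet\mathrm{dR}_R$. All these functors satisfy quasisyntomic descent. We refer to [BL], §§5.5 and 7.4, and to [BMS]. We use the following three properties.

**(a)** The cone of $\mathrm{gr}^m\gamma:\mathrm{gr}^mP(R)\to\bigwedge^mL[-m]$ has a finite functorial filtration. Its graded pieces are the cones of multiplication by $m-i$ on $\bigwedge^iL[-i]$, for $0\le i<m$. Here $L=L_{R/\mathbb Z_p}$. (See [BL], Remark 5.5.8 and Proposition 5.5.12; cf. also [Mo], Theorem 1.2.)

**(b)** If $R$ is $p$-torsion free, the map $\gamma$ on $P^0(R)$ is the composite of $P^0(R)\to P^0(R/p)$ and a natural isomorphism $P^0(R/p)\cong\mathrm{dR}_R$. This isomorphism is linear over $\Delta_{R/p}\cong\mathrm{dR}_R$ ([BL], Theorem 5.4.2).

**(c)** If $R$ is quasisyntomic over $\mathbb F_p$, then $P^0(R)$ is the crystalline cohomology of $R$, and $p^n\varphi_n=\varphi\circ\iota$ ([BL], Theorem 4.6.1; [BMS], §8). If $R$ is moreover quasiregular semiperfect, then $P^0(R)$ is a $p$-torsion free module and $P^m(R)=\varphi^{-1}(p^mP^0(R))$.

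### 3.2. Good rings

Let $O$ be the completion of $\mathbb Z_p[p^{1/p^\infty}]$. Call a ring *good* if it is quasiregular semiperfectoid and admits a quasisyntomic map from $O$.

Let $X$ be proper, flat and lci over $\mathbb Z_p$. Its formal completion has a quasisyntomic cover whose Čech nerve is $\operatorname{Spf}R^\bullet$, with every $R^k$ good. To obtain it, take a finite affine cover, extend scalars to $O$, and apply [BMS], Lemmas 4.28 and 4.30. We fix such a cover.

The ring $A=\Delta_O$ is the $(p,z)$-adic completion of $\mathbb Z_p[z^{1/p^\infty}]$, with $\varphi(z)=z^p$. Put

$$\xi=p-z,\qquad\delta=\varphi(\xi)=p-z^p .$$

Let $R$ be good, and choose a quasisyntomic map $O\to R$. The following description is standard ([BS], §§7 and 12; [BL], §5.6).

**(d)** The $A$-algebra $\Delta_R$ lies in degree $0$. It is $(p,z)$-complete and $(p,z)$-completely flat, and its prismatic ideal $I$ is generated by $\delta$. The $m$-th Nygaard ideal is $\varphi^{-1}(\delta^m\Delta_R)$. It contains $\xi^m$, and the quotient by it is $p$-torsion free. A generator of $A\{1\}$ identifies this ideal with $P^m(R)$, and then

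$$\varphi_n=u\,\delta^{-n}\varphi\qquad\text{for some }u\in A^\times .$$

**(e)** By the Künneth formula, $\Delta_{R/p}=\Delta_R\hat\otimes_AA_{\rm crys}$. This is the $p$-completion of $\Delta_R\otimes_{\mathbb Z_p[z]}B$, where $B=\bigoplus_{b\ge0}\mathbb Z_p\,z^b/b!$. The Hodge filtration $F^m$ on $\mathrm{dR}_R\cong\Delta_{R/p}$ is a filtration by ideals.

### 3.3. The complexes $S_t$

For each of the modules $P$ above, let $P\langle t\rangle$ be the $(p,I)$-adic completion of $P[t]$. For the modules attached to $R/p$, and for $\mathrm{dR}_R/F^n$, this is the $p$-adic completion. Frobenius is extended so as to fix $t$. If $R$ is good, or quasiregular semiperfect of characteristic $p$, set

$$S_t(R):=\big[P^n(R)\langle t\rangle\xrightarrow{\ \iota-t\varphi_n\ }P^0(R)\langle t\rangle\big],$$

placed in degrees $0$ and $1$.

**Definition 3.1.** The complex $S_t(X)$ is the total complex of $S_t(R^\bullet)$. For a proper lci scheme $Y$ over $\mathbb F_p$, the complex $S_t(Y)$ is the $p$-completed fibre of $\iota-t\varphi_n:R\Gamma(Y,P^n)[t]\to R\Gamma(Y,P^0)[t]$.

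The complex $S_t(Y)$ is computed by the Čech complex of any quasiregular semiperfect cover. For the special fibre of $X$ it is therefore the total complex of $S_t(R^\bullet/p)$. By descent, the specializations at $t=1$ and $t=0$ are

$$S_1(X)=R\Gamma_{\rm syn}(X,\mathbb Z_p(n)),\qquad S_0(X)[1]=R\Gamma(X,P^0/P^n), \tag{5}$$

and likewise for $Y$.

**Lemma 3.2.** *Let $V$ be a derived $(p,z)$-complete $\mathbb Z_p[z]$-module. Let $w:V\to V$ be $\mathbb Z_p$-linear with $w(zx)=z^pw(x)$, and let $\epsilon$ belong to the ideal $(p,z)$. Then $1-\epsilon w$ is bijective.*

*Proof.* Put $v=\epsilon w$ and $K_k=[V\xrightarrow{z^k}V]\otimes^L\mathbb Z/p$. The pair $(z^{(p-1)k}v,\,v)$ defines an endomorphism of $K_k$, compatible with the transition maps $(z,1):K_{k+1}\to K_k$.

The cohomology groups of $K_k$ are modules over $\mathbb F_p[z]/z^k$. On them this endomorphism is $z$ times a Frobenius-semilinear map, so it is nilpotent. Hence $1-v$ is invertible on each $K_k$, and therefore on $R\lim_kK_k=V\otimes^L\mathbb Z/p$. Since $V$ is derived $p$-complete, $1-v$ is invertible on $V$. $\square$

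**Proposition 3.3.** *The complexes $S_t(X)$ and $S_t(Y)$ are perfect over $\mathcal R$.*

*Proof.* Both are derived $p$-complete, so it suffices to show that they are perfect modulo $p$. By (a) and properness, $R\Gamma(X,\mathrm{gr}^mP)$ and $R\Gamma(Y,\mathrm{gr}^mP)$ are perfect over $\mathbb Z_p$ for every $m$.

Let $R$ be good and let $m=2n+1$. By (d), $P^m/p$ is a submodule of $P^0/p$ which contains $z^m(P^0/p)$. Moreover $\varphi_n$ maps it into $z^{p(n+1)}(P^0/p)$, and $p(n+1)\ge m+1$. Since $P^0/p$ has no $z$-torsion, $t\varphi_n$ acts on $P^m\langle t\rangle/p$ as $zw$ with $w$ semilinear. By Lemma 3.2 the subcomplex

$$\big[P^m\langle t\rangle/p\to P^m\langle t\rangle/p\big]\subset S_t(R)/p$$

is acyclic. It is functorial in $R$. Hence $S_t(X)/p$ is a finite extension of shifts of the complexes $(R\Gamma(X,\mathrm{gr}^jP)/p)[t]$ with $j<m$, and these are perfect over $\mathbb F_p[t]$.

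Next consider $Y$, again modulo $p$. The cone of $\iota$ is perfect. On quasiregular semiperfect rings, (c) gives $\varphi_n(P^{n+1})\subset pP^0$. So $t\varphi_n$ factors modulo $p$ through the perfect complex $R\Gamma(Y,\mathrm{gr}^nP)[t]$. In the quotient of the derived category of $\mathbb F_p[t]$ by the perfect complexes, $\iota-t\varphi_n$ is thus equal to $\iota$, which is an isomorphism there. Its fibre is therefore perfect. $\square$

## 4. The exponential map

In this section we extend the Beilinson fibre sequence over the closed unit disc.

Let $R$ be good. By (b) there is a map $P^n(R/p)\subset\mathrm{dR}_R\to\mathrm{dR}_R/F^n$. It vanishes on the image of $P^n(R)$, because $\gamma$ is filtered. We obtain two maps of complexes whose composite is zero:

$$S_t(R)\longrightarrow S_t(R/p)\longrightarrow(\mathrm{dR}_R/F^n)\langle t\rangle. \tag{6}$$

Take $t=1$ and $R=\mathcal O_{\mathbb C_p}$, and invert $p$. Then (6) becomes the fundamental exact sequence

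$$0\to\mathbb Q_p(n)\to (B^+_{\rm crys})^{\varphi=p^n}\to B_{\rm dR}^+/F^n\to0,$$

from which Bloch and Kato define their exponential.

**Proposition 4.1.** *For every good ring $R$, the total complex of (6) is acyclic after inverting $p$.*

*Proof.* Trivialize the twist as in (d). Write

$$M=P^0(R)\langle t\rangle,\qquad N^j=P^j(R)\langle t\rangle,\qquad\overline M=P^0(R/p)\langle t\rangle,$$

and let $F^j\subset\overline M$ be the Hodge filtration. Put $r=n+1$.

*Step 1: reduction.* The module $M$ is complete and completely flat over $\mathbb Z_p[[z]]$. So it can be written $V[[z]]$, where $V$ is the $p$-completion of a free $\mathbb Z_p$-module. By (e),

$$\overline M=\Big\{\sum_{b\ge0}v_b\frac{z^b}{b!}\ :\ v_b\in V,\ v_b\to0\Big\}.$$

In particular $M\subset\overline M$. By (a), the kernel and cokernel of $M/N^j\to\overline M/F^j$ are killed by a power of $p$, and the source is torsion free. Hence there is an integer $c\ge0$ such that

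$$M\cap F^j=N^j\ \text{ for all } j,\qquad p^c\overline M\subset M+F^r. \tag{7}$$

After inverting $p$, the module $P^n(R/p)\langle t\rangle$ becomes $\overline M[1/p]$. The second map of (6) is then surjective, with kernel $[F^n[1/p]\to\overline M[1/p]]$. We must therefore show that

$$1-tu\,\delta^{-n}\varphi:\ (F^n/N^n)[1/p]\longrightarrow(\overline M/M)[1/p] \tag{8}$$

is bijective. We do so by constructing a lattice on which Lemma 3.2 applies.

*Step 2: two estimates.* Choose $h$ such that $p^{c+r}$ divides $h!$. In particular $h\ge r$. Let $J\subset\overline M$ consist of the series with $v_b=0$ for $b<ph$. It is the closed ideal generated by the elements $z^b/b!$ with $b\ge ph$. Since $(pb)!/b!$ has valuation $b$,

$$\varphi(J)\subset p^{ph}J\subset p^rJ. \tag{9}$$

The element $(z^p/p)^k$ is a unit multiple of $k!\cdot z^{pk}/(pk)!$. Consequently the series

$$\delta^{-r}=p^{-r}\sum_{k\ge0}\binom{k+r-1}{k}\Big(\frac{z^p}{p}\Big)^k$$

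converges in $p^{-r}\overline M$. Separating the terms with $k<h$ from the others gives

$$\delta^{-r}M\subset p^{-r-h}M+p^{c}J. \tag{10}$$

*Step 3: the lattice.* Put $s=r+h$ and

$$M'=M+p^{s+c}J.$$

Since $(ph)!\,\overline M\subset M+J$, we have $M'[1/p]=\overline M[1/p]$. We claim that

$$M'=M+(F^r\cap M'),\qquad\delta^{-r}\varphi(F^r\cap M')\subset M'. \tag{11}$$

Let $x=x_0+p^{s+c}j$, with $x_0\in M$ and $j\in J$. By (7) we can write $p^cj=a+g$, with $a\in M$ and $g\in F^r$. Then

$$x=(x_0+p^sa)+p^sg .$$

The first term lies in $M$, so the second lies in $F^r\cap M'$. This proves the first assertion of (11).

Suppose now that $x\in F^r$. The first term then lies in $M\cap F^r=N^r$, which $\delta^{-r}\varphi$ maps into $M$. For the second term,

$$\delta^{-r}\varphi(p^sg)=p^{s+c}\,\delta^{-r}\varphi(j)-p^s\,\delta^{-r}\varphi(a).$$

By (9), $\delta^{-r}\varphi(j)$ lies in $J$. By (10), $p^s\delta^{-r}\varphi(a)$ lies in $M+p^{s+c}J$. This proves the second assertion.

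*Step 4: conclusion.* The $\mathbb Z_p[z]$-modules $M$, $J$ and $\overline M$ are derived $(p,z)$-complete. For the last two, note that $z^p$ is divisible by $p$ in $B$. Hence $M'$ and $Q=M'/M$ are derived complete as well. By (7) and (11), the inclusions induce isomorphisms

$$(F^r\cap M')/N^r\ \cong\ (F^n\cap M')/N^n\ \cong\ Q.$$

Multiplication by $tu$ preserves $M$ and $J$. So (11) shows that $tu\,\delta^{-r}\varphi$ induces a semilinear endomorphism $w$ of $Q$. As $r=n+1$, the map (8) is obtained from $1-\delta w:Q\to Q$ by inverting $p$. This last map is bijective by Lemma 3.2. $\square$

Apply (6) to $R^\bullet$, and let $\mathcal C$ be the total complex of

$$S_t(X)\to S_t(Y)\to D(X)\otimes\mathcal R .$$

The Čech complexes involved lie in nonnegative degrees, so Proposition 4.1 gives $\mathcal C[1/p]\simeq0$. By Proposition 3.3, $\mathcal C$ is perfect. We have proved:

**Corollary 4.2.** *The element $\operatorname{ch}(\mathcal C)$ is a power of $p$. After inverting $p$ there is an exact triangle*

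$$S_t(X)\to S_t(Y)\to D(X)\otimes\mathcal R\xrightarrow{\ \exp\ }S_t(X)[1]. \tag{12}$$

This defines the exponential. Its determinant at $t=0$ can be computed directly.

**Lemma 4.3.** *At $t=0$ the exponential is an isomorphism over $\mathbb Q_p$, and $\det(S_0(X)[1])=\Gamma(X,n)\cdot\det D(X)$.*

*Proof.* Let $R$ be good, and invert $p$. By (a), an element of $\mathrm{dR}_R/F^n$ is the image of some $y\in P^0(R)$. The image of $y$ in $P^n(R/p)[1/p]$ lifts this element in (6). At $t=0$ the differential of this lift is again the image of $y$. The connecting map is therefore, up to sign, the inverse of

$$\gamma:P^0/P^n\to\mathrm{dR}/F^n .$$

It follows from (5) that the required factor is $\operatorname{ch}$ of the cone of $R\Gamma(X,\gamma)$. The complex $R\Gamma(X,\bigwedge^iL[-i])$ has Euler characteristic $\chi_i$. By (a), the factor is

$$\prod_{0\le i<m<n}(m-i)^{\chi_i}=\prod_{0\le i<n}(n-1-i)!^{\chi_i}=\Gamma(X,n).\qquad\square$$

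## 5. The special fibre and its zeta function

Let $Y$ be a proper lci scheme over $\mathbb F_p$. Its crystalline cohomology need not be finitely generated. The complex $S_t(Y)[1/p]$ nevertheless depends only on rigid cohomology. The latter is finite-dimensional [Be], and by [EL]

$$Z(Y,T)=\prod_i\det\big(1-T\varphi\mid H^i_{\rm rig}(Y)\big)^{(-1)^{i+1}}. \tag{13}$$

Let $S_t^{\rm rig}(Y)$ be the fibre of $1-p^{-n}t\varphi$ on $R\Gamma_{\rm rig}(Y)\otimes\mathcal R[1/p]$.

**Lemma 5.1.** *Let $f\in\mathbb Z_p[t]$ be monic, and put $E=\mathbb Q_p[t]/(f)$. There is an isomorphism $S_t^{\rm rig}(Y)\otimes^LE\cong S_t(Y)\otimes^LE$, natural in $Y$.*

*Proof.* By (c), the right-hand side is the fibre of $1-p^{-n}t\varphi$ on $R\Gamma_{\rm crys}(Y)\otimes_{\mathbb Z_p}E$. Now apply Proposition 8.1. $\square$

**Proposition 5.2.** *The complex $S_t(Y)$ has torsion cohomology, and $\operatorname{ch}S_t(Y)=p^a\,Z(Y,p^{-n}t)$ for some integer $a$.*

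*Proof.* The complex $S_0(Y)$ is killed by a power of $p$. So the perfect complex $S_t(Y)$ is acyclic at the prime $(t)$, and its cohomology is torsion.

Let $f$ be monic and irreducible. Suppose $K$ is a perfect torsion complex over the discrete valuation ring $\mathcal R_{(f)}$. For large $k$, the length of $H^i(K/f^k)$ is the sum of the lengths of $H^i(K)$ and $H^{i+1}(K)$. These sums determine the individual lengths.

By Lemma 5.1, applied to the powers of $f$, the cohomology groups of $S_t(Y)$ and of $S_t^{\rm rig}(Y)$ thus have the same lengths at $(f)$. By (13), $\operatorname{ch}S_t(Y)$ and $Z(Y,p^{-n}t)$ have the same order at $(f)$. Their quotient is therefore a unit of $\mathcal R[1/p]$, and we conclude by (4). $\square$

## 6. Proof of Theorems 1.1 and 1.2

*Proof of Theorem 1.1.* Perfectness is Proposition 3.3. By Proposition 5.2 and the triangle (12), the exponential is an isomorphism over the fraction field of $\mathcal R$.

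The definition of $\mathcal C$ gives

$$\det\mathcal C=\det S_t(X)\otimes{\det}^{-1}S_t(Y)\otimes\det(D(X)\otimes\mathcal R).$$

Hence $\det(S_t(X)[1])=g\cdot\det(D(X)\otimes\mathcal R)$, with $g=\operatorname{ch}(\mathcal C)\operatorname{ch}S_t(Y)$. By Corollary 4.2 and Proposition 5.2 we may take

$$g=p^b\,Z(Y,p^{-n}t)$$

for some integer $b$.

Both $\mathcal C$ and $S_t(Y)$ have finite cohomology at $t=0$, so this identity can be specialized there. Since $Z(Y,0)=1$, Lemma 4.3 shows that $p^b$ and $\Gamma(X,n)$ differ by a unit of $\mathbb Z_p$. This proves (2). $\square$

**Corollary 6.1.** *Suppose that $p^n$ is not an eigenvalue of $\varphi$ on $H^*_{\rm rig}(Y)$. Then the volume of $R\Gamma_{\rm syn}(X,\mathbb Z_p(n))[1]$ relative to $D(X)$ is*

$$\big|\Gamma(X,n)\,\zeta(Y,n)\big|_p .$$

*The hypothesis holds if $n>\dim Y$.*

*Proof.* By Lemma 5.1, $S_1(Y)$ has finite cohomology. So (2) can be specialized at $t=1$. The slopes of $H^*_{\rm rig}(Y)$ lie between $0$ and $\dim Y$ by [CL], which gives the last assertion. $\square$

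*Proof of Theorem 1.2.* Let $Y=\mathcal X_{\mathbb F_p}$ and $n>\dim\mathcal X$. For $\ell\ne p$, proper base change identifies $R\Gamma(\mathcal X_{\mathbb Z_p},\mathbb Z_\ell(n))[1]$ with the cone of $1-p^{-n}\mathrm{Fr}$ on $R\Gamma(Y_{\overline{\mathbb F}_p},\mathbb Z_\ell)$. Its cohomology is finite by Deligne's bounds on weights. By the trace formula, the alternating product of the orders of these groups is $|\zeta(Y,n)|_\ell$.

By definition, $\mu_p(\mathcal X,n)$ is the product of these numbers over all $\ell\ne p$, multiplied by the volume of Corollary 6.1. The product formula for the positive rational number $\zeta(Y,n)$ gives

$$\mu_p(\mathcal X,n)=|\Gamma(\mathcal X,n)|_p\prod_\ell|\zeta(Y,n)|_\ell=\frac{|\Gamma(\mathcal X,n)|_p}{\zeta(Y,n)} .$$

The Euler product for $\zeta(\mathcal X,n)$ converges. The first equality of (3) follows from the product formula for $\Gamma(\mathcal X,n)$, and the second is Lemma 2.1. $\square$

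**Remark 6.2.** (i) For $X=\operatorname{Spec}\mathbb Z_p$, Corollary 6.1 gives the volume $p^{-n}|(n-1)!|_p$. This agrees with the computation of [BK], Theorem 4.2.

(ii) Here is a check with bad reduction. Let $X$ be the blow-up of $\mathbb P^1_{\mathbb Z_p}$ at an $\mathbb F_p$-point, and let $n\ge2$. Syntomic cohomology is unchanged by the blow-up, because $\mathbb Z_p(n-1)(\mathbb F_p)=0$. The lattice $D$ acquires a group of order $p^{n-1}$ in degree $2$. The volume is therefore multiplied by $p^{1-n}$. This is the absolute value of the new Euler factor $(1-p^{1-n})^{-1}$.

## 7. The correction factor

Flach and Morin compare $X$ with the $eh$-cohomology of its special fibre, which is computed by resolving singularities. We carry out this comparison for any $n\ge1$.

Call *resolution* of $Y$ a finite cubical diagram $Y_\bullet$ of smooth proper $\mathbb F_p$-schemes over $Y$, obtained from $Y$ by iterated abstract blow-up squares. Such a diagram exists if $Y_{\rm red}$ has strict normal crossings. It always exists under the hypothesis of resolution of singularities used in [FM1] to define $C(\mathcal X,n)$. Under that hypothesis it computes the $eh$-cohomology of $\mathbb Z_p(n)$ and of $\Omega^i$ [Ge].

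Cohomology of $Y_\bullet$ means the total complex over the diagram. Put

$$\chi(Y_\bullet,n)=\sum_{i<n}\sum_j(-1)^{i+j}(n-i)\dim_{\mathbb F_p}H^j(Y_\bullet,\Omega^i).$$

Let $\Sigma_t$ be the fibre of $S_t(X)\to S_t(Y_\bullet)$. Thus $\Sigma_1$ is the syntomic cohomology of $X$ relative to $Y_\bullet$.

**Theorem 7.1.** *Let $X$ be proper, flat and lci over $\mathbb Z_p$, let $Y_\bullet$ be a resolution of its special fibre, and let $n\ge1$. The triangle (12) induces an isomorphism $D(X)[1/p]\cong\Sigma_1[1][1/p]$, under which*

$$\det(\Sigma_1[1])=\Gamma(X,n)\,p^{\chi(Y_\bullet,n)}\cdot\det D(X). \tag{14}$$

*Proof.* Rigid cohomology of proper schemes takes abstract blow-up squares to cartesian squares, by the localization sequence for cohomology with compact supports. Hence $R\Gamma_{\rm rig}(Y)\cong R\Gamma_{\rm rig}(Y_\bullet)$.

By Lemma 5.1, the map of perfect complexes $S_t(Y)\to S_t(Y_\bullet)$ is then an isomorphism at every closed point of $\operatorname{Spec}\mathcal R[1/p]$. So it is an isomorphism over $\mathcal R[1/p]$. The triangle (12) now gives

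$$D(X)\otimes\mathcal R[1/p]\cong\Sigma_t[1][1/p].$$

The determinant of this isomorphism is a unit of $\mathcal R[1/p]$. By (4), it has the same valuation at $t=1$ as at $t=0$.

At $t=0$ there is a triangle

$$\Sigma_0[1]\to R\Gamma(X,P^0/P^n)\to R\Gamma(Y_\bullet,P^0/P^n).$$

On a smooth $\mathbb F_p$-scheme one has $\mathrm{gr}^mP\cong\tau^{\le m}\Omega^\bullet$ ([BMS], §8.1). By the Cartier isomorphism, this has graded pieces $\Omega^i[-i]$ for $i\le m$. Each $\Omega^i[-i]$ therefore occurs $n-i$ times in $P^0/P^n$, and the third term of the triangle has $\operatorname{ch}=p^{\chi(Y_\bullet,n)}$. Together with Lemma 4.3, this gives (14). $\square$

The $p$-part of $C(\mathcal X,n)^{-1}$ is the factor by which $\det(\Sigma_1[1])$ differs from $p^{\chi(Y_\bullet,n)}\det D(X)$ ([FM1], Definition 5.6). The normalization is the one for which $C(\operatorname{Spec}\mathbb Z,n)=(n-1)!^{-1}$. We obtain:

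**Corollary 7.2.** *Let $\mathcal X$ be regular, proper and flat over $\mathbb Z$, and suppose that its closed fibres admit resolutions. Define $C(\mathcal X,n)$ by syntomic cohomology and the triangle (12). Then*

$$C(\mathcal X,n)^{-1}=\prod_{i<n,\ j}(n-1-i)!^{\,(-1)^{i+j}\dim H^j(\mathcal X_{\mathbb Q},\Omega^i)}\qquad\text{for all }n\ge1 .$$

With this definition, the special value conjecture of [FM1] is the same statement as the conjecture of [FM2] and [Mo]. The former was modelled on the Tamagawa number conjecture. The latter is formulated with topological Hochschild homology, and is known to be compatible with the functional equation [FM2].

## 8. Appendix: rigid and crystalline cohomology

The argument below is Dwork's device of enlarging a radius of convergence by means of Frobenius.

**Proposition 8.1.** *Let $Y$ be proper and lci over $\mathbb F_p$. Let $E$ be a finite-dimensional commutative $\mathbb Q_p$-algebra, and let $a\in E$. The natural map $R\Gamma_{\rm rig}(Y)\to R\Gamma_{\rm crys}(Y)[1/p]$, tensored with $E$, induces an isomorphism between the fibres of $1-a\varphi$.*

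*Proof.* Choose a finite affine cover of $Y$. Embed each member in a formal affine space over $\mathbb Z_p$, with its standard Frobenius lift. Embed each intersection in the product of the corresponding spaces.

Crystalline cohomology is computed by the Čech complex formed from the de Rham complexes of the completed divided power envelopes. As $Y$ is proper, rigid cohomology is computed in the same way from the de Rham complexes of the tubes. It therefore suffices to treat one affine scheme $U$, closed in a formal affine space with Frobenius lift $\Phi$.

Let $U$ be defined by $p,f_1,\dots,f_m$. For $k\ge0$ let $T_k$ be the affinoid defined by $|f_i|\le|p|^{1/p^k}$ for all $i$. The tube of $U$ is the increasing union of the $T_k$. Since $\Phi^*f_i\equiv f_i^p \pmod p$, the map $\Phi$ sends $T_{k+1}$ into $T_k$.

Let $\mathcal D$ be the completed divided power envelope. It contains $f_i^p/p$, and on $T_0$ the divided powers of the $f_i$ are bounded by $1$. So there are natural maps

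$$\mathcal O(T_1)\to\mathcal D[1/p]\to\mathcal O(T_0).$$

Let $K_0$ be the de Rham complex of $\mathcal D[1/p]$, and for $k\ge1$ let $K_k$ be that of $T_k$. We have restriction maps $\rho:K_{k+1}\to K_k$. Pullback by $\Phi$ gives maps $\sigma:K_k\to K_{k+1}$; for $k=0$ one first passes to $T_0$. Both $\rho\sigma$ and $\sigma\rho$ equal $\varphi$.

On the fibre of $1-a\varphi$ acting on $K_k\otimes E$, the endomorphism $a\varphi$ is homotopic to the identity. Hence $\varphi$ is invertible on this fibre. It follows that every $\rho$ induces an isomorphism between these fibres. The de Rham complex of the tube is $R\lim_kK_k$, and fibres commute with this limit. This proves the proposition. $\square$
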